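# A comparison principle for fully nonlinear equations on spaces of measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a comparison principle for semicontinuous viscosity solutions of fully nonlinear second-order equations on finite measures and on the Wasserstein space. No convexity is assumed. The drift, the branching rate, the idiosyncratic volatility and the common-noise volatility may all depend on the state, the measure and the controls of two opposing players. They need only be bounded and Lipschitz.

For nondegenerate idiosyncratic noise, the result holds with ordinary smooth test functions. For degenerate noise, we show that this notion fails, and we prove comparison with test functions that may label the mass. As a consequence, the Bellman–Isaacs equations of branching particle systems converge to a unique mean-field limit. The main tool is a smooth approximation of a transport cost that satisfies Ishii's inequality along optimal plans.

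## 1. Introduction

In finite dimensions, one theorem of Jensen and Ishii gives comparison for all Bellman–Isaacs equations with Lipschitz coefficients [1, 2]. On spaces of measures, the known results each require additional structure.

* **Semilinear equations.** Daudin–Seeger [3] and Daudin–Jackson–Seeger [4] treat constant nondegenerate idiosyncratic noise. The paper [4] includes nonconvex first-order Hamiltonians, constant common noise and particle convergence. Gangbo–Mayorga–Święch [5] treat equations without idiosyncratic noise by lifting to a Hilbert space.
* **Fourier metrics.** Following Soner–Yan [6], the papers [7, 8] double variables in a negative Sobolev norm, which requires Sobolev regularity of the controlled coefficients. Bayraktar–Ekren–He–Zhang [8] allow one smooth state- and law-dependent common-noise direction, in dimension one.
* **Finite measures.** Ekren–He–Lan–Tan [9] extend the Fourier method to finite measures. Their application to controlled branching assumes nondegenerate noise, Sobolev-regular coefficients and feedback controls with a fixed Lipschitz constant. They leave the particle limit open.
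* **Convex equations.** Controlled volatility is treated in [10, 11, 12] by comparison with a value function. The volatilities there do not depend on the measure, and any common noise is uncontrolled. In [11, 12], supersolutions are tested on an enlarged space of measures. Zhou–Touzi–Zhang [13] treat general control problems on a space of processes, with singular test functions that are not law invariant. For particle limits of control problems without branching, see [14].

To my knowledge, no general comparison theorem was known for Isaacs equations in which both players control each particle's volatility. We prove one (Theorem 1), together with existence and particle convergence (Theorem 2). Even for a single controller, these results give uniqueness with smooth test functions under controlled common noise, when the idiosyncratic noise is nondegenerate. They also remove the regularity and feedback restrictions of [9]. For bounded offspring numbers, they give the branching particle limit at the level of the dynamic programming equations.

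**The idea.** Transport costs have the right second-order structure for doubling variables, but they are not smooth. We mollify them. At each fixed pair of absolutely continuous measures, the Monge–Ampère equation restores the structure as the mollification vanishes. At singular measures, a small extra term sends the Laplacian to $-\infty$. Neither convergence is claimed to be uniform. However, the inequalities we need are linear in the test function, so Mazur's lemma makes them uniform for an **average over many mollification scales**. A different regularization of the Wasserstein distance was used by Bertucci–Lions [15].

## 2. Setting and results

Let $\mathcal M$ be the set of nonzero finite nonnegative measures on $\mathbb R^d$ with finite second moment, and let $\mathcal P\subset\mathcal M$ be the probability measures. The state space $\mathcal S$ is either $\mathcal M$ or $\mathcal P$. Write $|\mu|$ for the mass.

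Convergence in $\mathcal S$ means weak convergence with bounded second moments. Semicontinuity and compactness are understood sequentially. This convergence implies convergence in
$$d_1(\mu,\mu')=\sup\{\langle\mu-\mu',g\rangle:\ |g(0)|\le1,\ \operatorname{Lip}g\le1\},$$
which is the 1-Wasserstein distance on $\mathcal P$.

### Test functions

A *labelled measure* is a measure $m$ on $\mathbb R^d\times\mathcal Z$, with $\mathcal Z$ compact metric, whose first marginal $\bar m$ lies in $\mathcal S$. A *test function* has the form
$$\varphi(t,m)=\Theta(t,\langle m,e\rangle),\qquad \Theta\in C^2,\quad e=(e_1,\dots,e_k).$$
Each $e_i(x,z)$ is either $|x|^2$, or is bounded and continuous together with its first two $x$-derivatives. We say that $\varphi$ has *bounded type* if $|x|^2$ is not used, and is *plain* if $\mathcal Z$ is a point. Its linear derivative is $f=\delta\varphi/\delta m=\sum_i\partial_i\Theta\,e_i$. On $f$ and $e$, the symbol $D$ acts in $x$ only.

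We write $\mathbb E$ for integration on a finite measure space, not necessarily of mass one. A *realization* of $m$ is a triple $(X,Z,W)$ with $W\ge0$ and $m=\mathbb E[W\delta_{(X,Z)}]$. A *direction* is a bounded random vector $\alpha=(\xi,c)\in\mathbb R^d\times\mathbb R$. The first two derivatives of $\varphi$ at $h=0$ along $\mathbb E[W(1+hc)\delta_{(X+h\xi,Z)}]$ are
$$\begin{aligned}
\partial\varphi[\alpha]&=\mathbb E[W(cf+\xi\cdot Df)],\\
\partial^2\varphi[\alpha]&=\mathbb E[W(\xi\cdot D^2f\,\xi+2c\,\xi\cdot Df)]+\sum_{i,j}\partial_{ij}\Theta\,y_iy_j,
\end{aligned}\tag{1}$$
where $y_i=\mathbb E[W(ce_i+\xi\cdot De_i)]$.

### Hamiltonians

A *coefficient* is a bounded random tuple $\kappa=(\ell,\beta,\sigma,\tau_1,\dots,\tau_q)$. Here $q$ is fixed, $\ell$ is scalar, $\sigma$ is a $d\times d$ matrix, and $\beta,\tau_j$ are directions. Put
$$\mathcal L^\kappa\varphi=\mathbb E[W\ell]+\partial\varphi[\beta]+\tfrac12\mathbb E[W\operatorname{tr}(\sigma\sigma^\top D^2f)]+\tfrac12\sum_j\partial^2\varphi[\tau_j].$$
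The four terms describe running cost, drift and branching, idiosyncratic noise, and common noise. The common noise may also multiply the mass, as in the Zakai equation.

We study
$$-\partial_tu-H(t,\mu,u)=0\qquad\text{on }(0,T)\times\mathcal S\tag{2}$$
under one structure condition on the real-valued Hamiltonian $H(t,m,\varphi)$.

**(S)** There is $L$ such that, for all $(t,m,\varphi)$ and $(t',m',\varphi')$, and all realizations of $m,m'$ on a common space,
$$H(t,m,\varphi)-H(t',m',\varphi')\le\sup\big(\mathcal L^\kappa\varphi-\mathcal L^{\kappa'}\varphi'\big).$$
The supremum is over coefficients on extensions of that space with $|\kappa|,|\kappa'|\le L$ and
$$|\kappa-\kappa'|\le L\varrho,\qquad \varrho=|t-t'|+|X-X'|+d_1(\bar m,\bar m')+\frac{|W-W'|}{W+W'},$$
where $0/0=0$.

We sometimes also assume ellipticity.

**(E)** For some $\lambda>0$, the supremum can be restricted to $\sigma\sigma^\top,\ \sigma'\sigma'^\top\ge2\lambda I$.

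**Example A (games).** Let $\mathsf A,\mathsf B$ be compact metric spaces. Let $\kappa(t,x,\mu,a,b)$ be bounded, continuous, and uniformly Lipschitz in $(t,x,\mu)$ for $d_1$. Set
$$H(t,m,\varphi)=\inf_a\sup_b\mathcal L^{\kappa(t,X,\bar m,a,b)}\varphi.\tag{3}$$
Here $a$ is a random control on an extension of the space, and $b$ is a random control on a further extension. Equivalently, one extends $m$ by a coordinate in $\mathsf A$ and then by a coordinate in $\mathsf B$. Using the same controls for both realizations proves (S). Without common noise, and with $\beta=(\eta,c)$, this is the familiar expression
$$\int\min_a\max_b\big\{\ell+cf+\eta\cdot Df+\tfrac12\operatorname{tr}(\sigma\sigma^\top D^2f)\big\}\,dm.$$
Controls shared by the whole population, and the uniformly Lipschitz feedbacks of [9], satisfy (S) for the same reason.

**Example B (general elliptic operators).** Let $H=\int F(t,x,\bar m,j)\,dm$ with $j=(f,Df,D^2f)$. Suppose $F$ is uniformly elliptic, Lipschitz in $j$, bounded at $j=0$, and $C(1+|j|)$-Lipschitz in $(t,x,\mu)$. Then (S) and (E) hold. Indeed, linearizing between $j$ and $j'$ gives
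$$WF(j)-W'F'(j')=k\cdot(Wj-W'j')+O\big(\varrho W(1+|j|)+\varrho W'(1+|j'|)\big),$$
with $k$ bounded and uniformly elliptic. Where $\varrho$ is small, absorb the error into the coefficients. Elsewhere, linearize the two terms separately at $0$.

### Results

An upper semicontinuous $u$ on $(0,T]\times\mathcal S$ is a **labelled subsolution** if
$$-\partial_t\varphi(t,m)-H(t,m,\varphi)\le0$$
whenever $t<T$ and $u(t,\bar m)-\varphi(t,m)$ has a local maximum at $(t,m)$ for the weak topology. It is a **plain subsolution** if this is required only for plain test functions. Supersolutions are defined symmetrically, and a solution is both.

The plain notion is the ordinary Crandall–Lions notion, with cylindrical test functions. The labelled notion is modelled on the supersolutions of [11, 12].

**Theorem 1 (comparison).** Assume (S). Let $u$ and $-v$ be upper semicontinuous on $(0,T]\times\mathcal S$ and bounded above by $C+C\langle\mu,1+|x|\rangle$. Suppose $u(T,\cdot)\le v(T,\cdot)$. Then $u\le v$ in each of the following cases:

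* (a) $u$ is a labelled subsolution and $v$ is a labelled supersolution of (2);
* (b) (E) holds, $u$ is a plain subsolution, and $v$ is a plain supersolution.

For the particle system, take Example A with two restrictions. First, the common noise does not change mass, so $\tau$ is a $d\times q$ matrix. Second, $c=\sum_{n=0}^{n_0}(n-1)r_n$, where $r_n\ge0$ is the rate at which a particle is replaced by $n$ offspring. The rates have the same regularity as $\kappa$. Let $G$ be uniformly $d_1$-continuous on subsets of $\mathcal M\cup\{0\}$ of bounded mass, with $|G|\le C(1+|\mu|)$.

For $\mathbf x=(x_1,\dots,x_k)$, put $\mu_{\mathbf x}=N^{-1}\sum_i\delta_{x_i}$. Let $\mathbf x^{i,n}$ be obtained by replacing $x_i$ with $n$ copies. For $1\le k\le N^2$, consider
$$\begin{aligned}
-\partial_tu^N=\min_{\mathbf a\in\mathsf A^k}\max_{\mathbf b\in\mathsf B^k}\Big\{&\sum_i\Big[\frac{\ell_i}N+\eta_i\cdot D_iu^N+\tfrac12\operatorname{tr}(\sigma_i\sigma_i^\top D^2_{ii}u^N)\Big]\\
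&+\tfrac12\sum_{i,i'}\operatorname{tr}(\tau_i^\top D^2_{ii'}u^N\,\tau_{i'})+\sum_{i,n}r_{n,i}\big(u^N(t,\mathbf x^{i,n})-u^N(t,\mathbf x)\big)\Big\}.
\end{aligned}\tag{4}$$
A subscript $i$ on a coefficient means evaluation at $(t,x_i,\mu_{\mathbf x},a_i,b_i)$. Set $u^N=G(\mu_{\mathbf x})$ if $t=T$, $k=0$ or $k>N^2$. The bounded viscosity solution is symmetric, so we write it as $u^N(t,\mu_{\mathbf x})$.

**Theorem 2 (existence and particle limit).** There is a continuous $u$ on $(0,T]\times\mathcal M$ such that $u^N(t_N,\mu_N)\to u(t,\mu)$ whenever $(t_N,\mu_N)\to(t,\mu)$. It is the unique labelled solution of (2)–(3) with $u(T,\cdot)=G$ and $|u|\le C(1+|\mu|)$. If $\sigma\sigma^\top$ is uniformly positive definite, it is also the unique such plain solution. Without branching, the same holds on $\mathcal P$ with exactly $N$ particles.

**Theorem 3 (smooth test functions do not suffice without ellipticity).** Theorem 1(b) is false without (E), even for a first-order equation of the form (3) on $\mathcal P$, with $d=1$ and $d_1$-Lipschitz functions $u,v$.

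We obtain no rate in Theorem 2. We also do not decide whether labels can be dropped for degenerate *convex* equations.

## 3. A smooth transport cost

Fix a torus $\mathbb T=\mathbb R^d/\Lambda\mathbb Z^d$ and $R\ge1$. Let $\mathcal M_R$ be the weakly compact set of measures on $\mathbb T$ with mass in $[1/R,R]$. In this section, $C$ and $c_*>0$ may depend on $d,\Lambda,R$.

A *plan* between $\mu$ and $\mu'$ consists of variables $Y\in\mathbb T$, $V\in\mathbb R^d$ and $W,W'>0$ such that, with $Y'=Y-V$,
$$\mu=\mathbb E[W\delta_Y],\qquad\mu'=\mathbb E[W'\delta_{Y'}].$$
Put $\omega(w)=w-1-\log w$ and
$$\mathcal W(\mu,\mu')=\inf_{\text{plans}}\mathbb E\big[\tfrac12|V|^2+\omega(W)+\omega(W')\big].$$
This is the Gaussian Hellinger–Kantorovich cost of Liero–Mielke–Savaré [16].

For $\Phi(\mu,\mu')$ with linear derivatives $f,f'$, define
$$\Delta\Phi=\langle\mu,\Delta f\rangle+\langle\mu',\Delta f'\rangle.$$
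Define $\partial\Phi[\alpha,\alpha']$ and $\partial^2\Phi[\alpha,\alpha']$ as in (1), moving both measures at once.

**Theorem 4.** There is an absolute constant $C_0$ with the following property. For every $\Lambda,R$ and $\theta>0$, there is a smooth function $\Phi$ of finitely many Fourier coefficients of $(\mu,\mu')$ such that $|\Phi-\mathcal W|\le\theta$ on $\mathcal M_R^2$ and
$$\max\big(\partial\Phi[\alpha,\alpha'],\ \partial^2\Phi[\alpha,\alpha']\big)\le C_0\big(\mathcal W+\mathbb E|\alpha-\alpha'|^2\big)+\theta\big(1+(\Delta\Phi)^-\big).\tag{5}$$
The inequality holds for all $\mu,\mu'\in\mathcal M_R$, every optimal plan between them, and all directions with $|\alpha|,|\alpha'|\le1$.

### 3.1 Transport facts

Call continuous functions $\psi,\psi'$ *admissible* if $\psi(y)+\psi'(y')\le\frac12\operatorname{dist}(y,y')^2$. Call them *conjugate* if each is the largest function admissible with the other. We use two classical facts about quadratic transport on $\mathbb T$ [17, 18].

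**(T1)** Let $\psi,\psi'$ be conjugate Kantorovich potentials for $L^1$ densities $p,p'$ of equal mass. Then $\frac12|y|^2-\psi$ and $\frac12|y|^2-\psi'$ are convex. The optimal coupling is unique. It is induced by $\mathsf T=\mathrm{id}-D\psi$, whose a.e. inverse is $\mathrm{id}-D\psi'$. The Alexandrov Hessian $A=I-D^2\psi$ satisfies, $p$-a.e.,
$$A>0,\qquad p=p'(\mathsf T)\det A,\qquad I-D^2\psi'(\mathsf T)=A^{-1}.$$

**(T2)** If $p,p'$ are positive and Lipschitz, the potentials are $C^{2,s}$ for some $s>0$.

We also need the duality formula of [16], whose short proof we recall:
$$\mathcal W(\mu,\mu')=\max_{\text{admissible}}\ \langle\mu,1-e^{-\psi}\rangle+\langle\mu',1-e^{-\psi'}\rangle.\tag{6}$$
The identity $w(1-e^{-a})=a+\omega(w)-\omega(we^{-a})$ gives "$\ge$".

For the converse, restrict to conjugate pairs with nonnegative value. These pairs are uniformly Lipschitz and satisfy $\langle\mu,e^{-\psi}\rangle+\langle\mu',e^{-\psi'}\rangle\le2R$. They are therefore uniformly bounded below, and by admissibility also above. So a maximizer exists.

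Differentiating toward any other admissible pair shows that $e^{-\psi}\mu$ and $e^{-\psi'}\mu'$ have equal mass, and that $\psi,\psi'$ are Kantorovich potentials for them. Their optimal coupling, with weights $e^\psi,e^{\psi'}$, gives equality in (6).

Consequently, every optimal plan and every maximizing pair satisfy
$$W=e^{\psi(Y)},\qquad W'=e^{\psi'(Y')},\qquad\psi(Y)+\psi'(Y')=\tfrac12|V|^2.\tag{7}$$
In particular,
$$W+W'-2=\tfrac12|V|^2+\omega(W)+\omega(W')\ge0,\qquad\mathbb E1\le R.\tag{8}$$
Formula (6) also shows that $\mathcal W$ is continuous.

### 3.2 Proof of Theorem 4

**Step 1: mollification.** Let $k_n$ be an approximate identity of even, strictly positive trigonometric polynomials. Put
$$\mu_n=k_n*\mu,\qquad\mu_n'=k_n*\mu',\qquad\mathcal W_n(\mu,\mu')=\mathcal W(\mu_n,\mu_n').$$
By (6), $\mathcal W_n\to\mathcal W$ uniformly.

The maximizing pair $(\psi_n,\psi_n')$ is unique by (7), and is $C^{2,s}$ by (T2). Write
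$$p_n=e^{-\psi_n}\mu_n,\qquad p_n'=e^{-\psi_n'}\mu_n',\qquad\mathsf T_n=\mathrm{id}-D\psi_n,\qquad A_n=I-D^2\psi_n.$$
By (7), the equation $p_n=p_n'(\mathsf T_n)\det A_n$ reads
$$\log\det(I-D^2\psi_n)+2\psi_n-\tfrac12|D\psi_n|^2+\log\mu_n'(y-D\psi_n)=\log\mu_n.$$
Conversely, any solution with $I-D^2\psi_n>0$ gives equality in (6).

The linearized operator has the form $-\operatorname{tr}(A_n^{-1}D^2\,\cdot)+b\cdot D+2$. It is invertible from $C^{2,s}$ to $C^s$, by the maximum principle and Schauder theory. The implicit function theorem now shows that $\mathcal W_n$ is a smooth function of finitely many Fourier coefficients, near their compact range. Extend it by a cutoff.

By (6), its linear derivative in $\mu$ is $f_n=k_n*(1-e^{-\psi_n})$. Hence
$$|f_n|+|Df_n|\le C,\qquad D^2f_n\le k_n*\big(e^{-\psi_n}(I-A_n)\big)\le CI.\tag{9}$$
The same holds for $f_n'$.

**Step 2: a second-derivative bound.** First let the directions be functions of position: $a=(\xi,c)$ for $\mu$, and $a'=(\xi',c')$ for $\mu'$, both bounded by $1$.

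Take the optimal plan $(\tilde Y,\tilde V,\tilde W,\tilde W')$ between $\mu_n$ and $\mu_n'$, with integral $\mathbb E_n$. Given this plan, sample $Y_n$ from $k_n(\tilde Y-y)\mu(dy)/\mu_n(\tilde Y)$, and sample $Y_n'$ similarly. Evaluate $a$ at $Y_n$ and $a'$ at $Y_n'$.

Multiply the underlying measure by $1+hc$, move the endpoints by $h\xi$ and $h\xi'$, and use the weights $\tilde W$ and $\tilde W'(1+hc')/(1+hc)$. This is a plan between the mollifications of the perturbed measures, and it is optimal at $h=0$. Differentiating its cost twice gives
$$\begin{aligned}
\partial^2\mathcal W_n[a,a']&\le\mathbb E_n\big[|\xi-\xi'|^2+2c\,\tilde V\cdot(\xi-\xi')+(c-c')^2\big]\\
&\le2\,\mathbb E_n|a(Y_n)-a'(Y_n')|^2+2\mathcal W_n.
\end{aligned}\tag{10}$$

Now take general directions on an optimal plan between $\mu$ and $\mu'$. Write
$$\alpha=a(Y)+\alpha_0,\qquad a(Y)=\mathbb E[\alpha\mid Y],\qquad\alpha_0=(\xi_0,c_0),$$
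and decompose $\alpha'$ in the same way with respect to $Y'$. Since $W$ is a function of $Y$ and $W'$ is a function of $Y'$, formula (1) gives
$$\begin{aligned}
\partial^2\mathcal W_n[\alpha,\alpha']={}&\partial^2\mathcal W_n[a,a']+\mathbb E\big[W(\xi_0\cdot D^2f_n\,\xi_0+2c_0\xi_0\cdot Df_n)\big]\\
&+\mathbb E\big[W'(\xi_0'\cdot D^2f_n'\,\xi_0'+2c_0'\xi_0'\cdot Df_n')\big].
\end{aligned}\tag{11}$$
By (9)–(11), both $\partial\mathcal W_n$ and $\partial^2\mathcal W_n$ are at most $C$, uniformly in $n$ and in all the data.

**Step 3: absolutely continuous measures.** Fix absolutely continuous $\mu,\mu'$, an optimal plan, and directions. We claim that
$$\limsup_n\max\big(\partial\mathcal W_n[\alpha,\alpha'],\partial^2\mathcal W_n[\alpha,\alpha']\big)\le C_0\big(\mathcal W+\mathbb E|\alpha-\alpha'|^2\big).\tag{12}$$

It suffices to argue along subsequences on which $(\psi_n,\psi_n')$ converges uniformly. The limit $(\psi,\psi')$ is a conjugate maximizing pair for $(\mu,\mu')$. Then $p_n\to p=e^{-\psi}\mu$ and $p_n'\to p'=e^{-\psi'}\mu'$ in $L^1$. By semiconcavity, the gradients of the potentials converge a.e.

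By (7) and (T1), $Y$ has distribution $p$, and
$$Y'=\mathsf T(Y),\qquad V=D\psi(Y)=-D\psi'(Y').$$

*First derivatives.* Boundedly and in measure,
$$Wf_n(Y)\to W-1,\qquad WDf_n(Y)\to V.$$
The corresponding primed limits are $W'-1$ and $-V$. Therefore
$$\partial\mathcal W_n[\alpha,\alpha']\to\mathbb E\big[V\cdot(\xi-\xi')+(c-c')(W-1)+c'(W+W'-2)\big].$$
Since $|c-c'|\le2$, the product $|c-c'||W-1|$ is at most an absolute constant times $|c-c'|^2+\omega(W)$. Together with (8), this proves the first-derivative part of (12).

*Strong convergence of Hessians.* We use the equality case of the arithmetic–geometric mean inequality, in the spirit of De Philippis–Figalli [19]. For continuous $g$,
$$\begin{aligned}
\int(|p_n'-g|\wedge1)(\mathsf T_n)\,p_n&=\int(|p_n'-g|\wedge1)\,p_n'\\
&\longrightarrow\int(|p'-g|\wedge1)\,p'=\int(|p'-g|\wedge1)(\mathsf T)\,p.
\end{aligned}$$
The limit can be made arbitrarily small by the choice of $g$, and $g(\mathsf T_n)\to g(\mathsf T)$ a.e. Hence $p_n'(\mathsf T_n)\to p'(\mathsf T)$ in $p$-measure. The Monge–Ampère equations then give $\det A_n\to\det A$ in $p$-measure.

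The nonnegative matrix measures $A_n\,dy$ converge weakly to $A\,dy$ plus a singular measure. Choose a compact set $B\subset\{p>0\}$ that is null for this singular measure and on which $A$ is continuous and positive definite. Such sets exhaust $p$.

Approximating $1_BA^{-1}$ from above by continuous nonnegative matrix fields gives
$$\limsup_n\int_B\operatorname{tr}Q_n\le d|B|,\qquad Q_n=A^{-1/2}A_nA^{-1/2}.$$
On the other hand, $\operatorname{tr}Q_n\ge d(\det Q_n)^{1/d}$, and $\det Q_n\to1$ in measure on $B$. It follows that $\operatorname{tr}Q_n\to d$ in $L^1(B)$.

The only nonnegative matrix with trace $d$ and determinant $1$ is $I$. So $Q_n\to I$ in measure, and also in $L^1(B)$ because $|Q_n|\le\operatorname{tr}Q_n$. Thus $1_BA_n\to1_BA$ in $L^1$.

By (9),
$$D^2f_n\le k_n*\big(e^{-\psi_n}(I-1_BA_n)\big).$$
The right side is uniformly bounded above and converges in $L^1$ to $e^{-\psi}(I-1_BA)$. Apply Fatou's lemma and let $B$ increase. This yields
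$$\limsup_n\mathbb E[W\xi_0\cdot D^2f_n\,\xi_0]\le\mathbb E[\xi_0\cdot(I-A(Y))\xi_0].$$
By (T1), the primed inequality holds with $A(Y)^{-1}$ in place of $A(Y)$. Moreover,
$$\xi_0\cdot A\xi_0+\xi_0'\cdot A^{-1}\xi_0'\ge2\xi_0\cdot\xi_0'.$$
So the sum of the last two terms in (11) has upper limit at most
$$\mathbb E\big[|\xi_0-\xi_0'|^2+2V\cdot(c_0\xi_0-c_0'\xi_0')\big]\le\mathbb E\big[|\alpha_0-\alpha_0'|^2+8|V||\alpha_0-\alpha_0'|\big].$$

*The remaining term of (11).* The distribution of $(Y_n,Y_n')$ converges weakly to that of $(Y,Y')$, because $p_n\to p$, $\mathsf T_n\to\mathsf T$, and $k_n$ concentrates at $0$. Its marginals are bounded by $C\mu$ and $C\mu'$. Approximating $a,a'$ in $L^2$ by continuous functions therefore gives
$$\mathbb E_n|a(Y_n)-a'(Y_n')|^2\to\mathbb E|a(Y)-a'(Y')|^2.$$
Finally, $Y$ and $Y'$ determine each other, so
$$\mathbb E|\alpha-\alpha'|^2=\mathbb E|a(Y)-a'(Y')|^2+\mathbb E|\alpha_0-\alpha_0'|^2.$$
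With (10), this proves (12) for an absolute constant $C_0$.

**Step 4: singular measures.** Let $J_n(\mu)=\mathcal W_n(\mu,\mathrm{Leb})$, where $\mathrm{Leb}$ is the uniform probability measure. By Steps 1 and 2, $0\le J_n\le C$, and its first and second directional derivatives are at most $C$.

For the pair $(\mu,\mathrm{Leb})$, the Monge–Ampère equation gives $\det A_n\ge c_*\mu_n$. By (9), after decreasing $c_*$,
$$\Delta J_n(\mu)\le\int(d-\operatorname{tr}A_n)\,p_n\le dR-c_*\int\mu_n^{1+1/d}.\tag{13}$$
If $\mu$ is not absolutely continuous, the right side tends to $-\infty$. Otherwise a subsequence of $\mu_n$ would converge weakly in $L^{1+1/d}$, and its limit would be a density for $\mu$. The first inequality in (13), applied to a general pair, also gives $\Delta\mathcal W_n\le2dR$.

**Step 5: averaging over scales.** Set
$$\Phi_n=\mathcal W_n+\nu\big(J_n(\mu)+J_n(\mu')\big),\qquad I_n=1+4dR-\Delta\Phi_n\ge1.$$
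Choose $\nu\in(0,1)$ so small that the added term and its first two directional derivatives are at most $\theta/2$.

Let $\mathcal G$ be the set of distributions of $(Y,V,W,W',\alpha,\alpha')$, over all optimal plans between measures in $\mathcal M_R$ and all directions bounded by $1$. By (7) and (8), these distributions have uniformly bounded mass and lie on a fixed compact set where $W,W'>0$. Optimality passes to weak limits because $\mathcal W$ is continuous. Hence $\mathcal G$ is weakly compact.

On $\mathcal G$, define
$$\mathcal E_n=\Big[\max(\partial\Phi_n,\partial^2\Phi_n)-C_0\big(\mathcal W+\mathbb E|\alpha-\alpha'|^2\big)-\theta I_n\Big]^+.$$
These functions are continuous by (1), and uniformly bounded by Step 2. They tend to zero at every point of $\mathcal G$: use (12) if both measures are absolutely continuous, and use $I_n\to\infty$ otherwise.

By dominated convergence, $\mathcal E_n\to0$ weakly in the Banach space $C(\mathcal G)$. Mazur's lemma gives a finite convex combination with $\sum w_n\mathcal E_n\le\theta$ everywhere. We may use only indices for which $|\Phi_n-\mathcal W|\le\theta$.

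Put $\Phi=\sum w_n\Phi_n$. The operators $\partial$, $\partial^2$ and $\Delta$ are linear. So (5) holds with its last term replaced by $2\theta(1+4dR-\Delta\Phi)$. Starting with $\theta/(2+8dR)$ in place of $\theta$ completes the proof. ∎

## 4. Proof of Theorem 1

Call $u:(0,T]\times\mathcal S\to[-\infty,\infty)$ *coercive* if every set $\{u\ge a\}$, $a\in\mathbb R$, is compact.

**Proposition 5.** Assume (S). Let $u,-v$ be coercive, with $u(T,\cdot)\le v(T,\cdot)$. Suppose that, for some $\gamma>0$ and all test functions of bounded type, $u$ satisfies the subsolution inequality with right side $-\gamma$, and $v$ satisfies the supersolution inequality with right side $\gamma$. Then $u\le v$. Under (E), plain test functions suffice.

*Proof.* Suppose $M=\max(u-v)>0$. The set
$$\mathcal K=\{u\ge\inf v\}\cup\{v\le\sup u\}$$
is compact. Choose $R$ so that all masses occurring in $\mathcal K$ lie in $[2/R,R/2]$. Below, $C$ is independent of $\varepsilon$.

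**Step 1: doubling variables.** For small $\varepsilon>0$, choose $\Lambda$ such that $\mu(|x|>\Lambda/4)\le\varepsilon^2$ on $\mathcal K$. Take $\Phi$ from Theorem 4 with $\theta=\varepsilon^2$, and let $f,f'$ be its linear derivatives.

In the plain case, put $\mathcal Z=\{0\}$. In the labelled case, let $\mathcal Z\subset\mathbb R^d$ be a closed ball about $0$ whose squared radius exceeds $4\sup(|f|+|f'|)$. Let $\hat m$ be the image of $m$ under $(x,z)\mapsto x+z\in\mathbb T$. Define
$$\Psi=\frac1\varepsilon\Big[\Phi(\hat m,\hat m')+\tfrac12\langle m+m',|z|^2\rangle+\tfrac12|t-t'|^2\Big].$$

By coercivity, $u(t,\bar m)-v(t',\bar m')-\Psi$ attains its maximum over masses in $[1/R,R]$. Testing on the diagonal shows that the maximum is at least $M-\varepsilon$. Since $\Psi\ge-\varepsilon$, both points of any maximizer lie in $\mathcal K$. In particular, the mass constraint is inactive.

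Steps 1–3 apply to **every** maximizer. Put
$$\mathcal D=\mathcal W(\hat m,\hat m')+\tfrac12\langle m+m',|z|^2\rangle+\tfrac12|t-t'|^2+\varepsilon^2.$$
Then
$$\mathcal D/\varepsilon\le u(t,\bar m)-v(t',\bar m')-M+3\varepsilon\le C.\tag{14}$$

**Step 2: closeness.** Take an optimal plan between $\hat m$ and $\hat m'$. By disintegration, extend it to realizations $(X,Z,W)$ of $m$ and $(X',Z',W')$ of $m'$, with $Y=X+Z$ and $Y'=X'+Z'$ in $\mathbb T$. Then
$$r:=|X-X'|\wedge1\le|V|+|Z|\wedge1+|Z'|\wedge1+1_{|X|>\Lambda/4}+1_{|X'|>\Lambda/4}.$$
We have $(\sqrt w-1)^2\le\omega(w)$, and hence $1\le2w+2\omega(w)$. These inequalities and (8) give
$$\mathbb E[(W+W')r^2]+\mathbb E(\sqrt W-\sqrt{W'})^2\le C\mathcal D.\tag{15}$$

Now use the identity
$$Wg-W'g'=(\sqrt W-\sqrt{W'})(\sqrt W\,g+\sqrt{W'}\,g')+\sqrt{WW'}\,(g-g').\tag{16}$$
Take $g=g(X)$ and $g'=g(X')$ for a function in the definition of $d_1$. Then $|g-g'|\le r(1+|X|+|X'|)$. Cauchy–Schwarz and the moment bounds on $\mathcal K$ yield
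$$d_1(\bar m,\bar m')\le C\sqrt{\mathcal D}.$$

As $\varepsilon\to0$, all limit points of maximizers therefore lie on the diagonal. By (14) and semicontinuity,
$$\mathcal D/\varepsilon\to0.\tag{17}$$
Also $u-v\ge M$ at each limit point, so $t,t'<T$ for small $\varepsilon$.

For coefficients allowed in (S), estimate (15) gives $\mathbb E[(W+W')|\kappa-\kappa'|^2]\le C\mathcal D$. Using $W+W'\ge2$ and (16), we obtain
$$\mathbb E|\kappa-\kappa'|^2\le C\mathcal D,\qquad\mathbb E[W\ell-W'\ell']\le C\sqrt{\mathcal D}.\tag{18}$$

**Step 3: labels bound the Laplacian.** In the labelled case, $m$ minimizes $\Psi$ among labelled measures with marginal $\bar m$. Differentiate along segments in this convex set. It follows that, for $m$-a.e. $(x,z)$, the label $z$ minimizes $f(x+z)+\frac12|z|^2$ over $\mathcal Z$.

By the choice of radius, the minimizer is interior, so $D^2f(x+z)\ge-I$. The same holds for $f'$. Thus, in the labelled case,
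$$\Delta\Phi\ge-2dR.\tag{19}$$

**Step 4: separating the variables.** We use a finite-dimensional reduction in the manner of Lions [20]. The function $\Psi$ depends smoothly on $(t,a,t',a')$, where $a=\langle m,e\rangle$ and $a'=\langle m',e\rangle$ for a finite bounded family $e$ containing $1$. Define
$$U(t,a)=\max_{\langle m,e\rangle=a}u(t,\bar m),\qquad U'(t',a')=\max_{\langle m',e\rangle=a'}\big(-v(t',\bar m')\big),$$
with $\max\varnothing=-\infty$. These functions are upper semicontinuous by coercivity, and $U+U'-\Psi$ has a local maximum. Truncating $U,U'$ from below near that point makes them finite and does not affect the argument.

Apply the theorem on sums [2, Theorem 3.2]. For any $\iota>0$, it gives limiting second-order superjets of $U$ and $U'$ whose gradients are those of $\Psi$ and whose Hessians satisfy
$$\operatorname{diag}(P,P')\le D^2\Psi+\iota I.$$
Each approximating jet yields a test function of bounded type touching $u$, or $-v$, at a measure attaining the maximum above. By coercivity, these measures converge along a subsequence. Their limits form a maximizer of Step 1 with the same $(t,a,t',a')$. Call it $(t,m,t',m')$ again.

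Condition (S), applied to almost surely convergent realizations, shows that $H$ passes to this limit. Let $\varphi,\varphi'$ be the quadratic test functions with the limiting jets. Their time derivatives sum to zero, so
$$2\gamma\le H(t,m,\varphi)-H(t',m',-\varphi').\tag{20}$$

**Step 5: the contradiction.** Apply (S) to (20), with the realizations of Step 2. Let $\chi$ be an independent random sign. For the columns of $\sigma$ and $\sigma'$, put $s_i=\chi(\sigma_i,0)$ and $s_i'=\chi(\sigma_i',0)$. The last term of (1) vanishes in these directions, so
$$\sum_i\partial^2\Phi[s_i,s_i']=\mathbb E\big[W\operatorname{tr}(\sigma\sigma^\top D^2f)+W'\operatorname{tr}(\sigma'\sigma'^\top D^2f')\big].$$
For $\iota$ small enough, depending on $\varepsilon$, we get
$$\begin{aligned}
\mathcal L^\kappa\varphi-\mathcal L^{\kappa'}(-\varphi')\le{}&C\sqrt{\mathcal D}+\frac{L\mathcal D}\varepsilon+\varepsilon\\
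&+\frac1\varepsilon\Big(\partial\Phi[\beta,\beta']+\tfrac12\sum_i\partial^2\Phi[s_i,s_i']+\tfrac12\sum_j\partial^2\Phi[\tau_j,\tau_j']\Big).
\end{aligned}$$
The term $L\mathcal D/\varepsilon$ accounts for the change of mass in $\frac12\langle m+m',|z|^2\rangle$.

Rescale the directions by a fixed constant, and apply (5) and (18). Since $\theta=\varepsilon^2\le\mathcal D$, the right side is at most
$$C\sqrt{\mathcal D}+C\mathcal D/\varepsilon+C\varepsilon(\Delta\Phi)^-.\tag{21}$$
In the labelled case, this tends to zero by (17) and (19), contradicting (20).

In the plain case, write $\sigma\sigma^\top=\lambda I+\tilde\sigma^2$, with $\tilde\sigma$ the positive square root, and do the same for $\sigma'$. By (E), $|\tilde\sigma-\tilde\sigma'|\le C|\sigma-\sigma'|$. Using $\tilde\sigma,\tilde\sigma'$ above gives the bound (21) plus $\lambda\Delta\Phi/(2\varepsilon)$.

* If $\Delta\Phi\le0$, this extra term absorbs the last term of (21) for small $\varepsilon$.
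* If $\Delta\Phi>0$, apply (5) with $\alpha=\alpha'$ equal to $\chi$ times each spatial unit vector. Summing gives $\Delta\Phi\le C\mathcal D$.

In both cases, (17) contradicts (20). ∎

*Proof of Theorem 1.* Extending the mass penalization of [9], put
$$\Pi_\delta(t,\mu)=\delta e^{K(T-t)}\mathcal V(\mu)+\frac\delta t,\qquad\mathcal V(\mu)=\langle\mu,|x|^2\rangle+|\mu|^2+|\mu|^{-1}.$$
Locally, $\Pi_\delta$ is a plain test function. Write $\mathcal L_0^\kappa$ for $\mathcal L^\kappa$ without the running cost. Formula (1) gives $|\mathcal L_0^\kappa\mathcal V|\le K\mathcal V$ for all $|\kappa|\le L$, if $K$ is large. Hence
$$-\partial_t\Pi_\delta-|\mathcal L_0^\kappa\Pi_\delta|\ge\delta/T^2.\tag{22}$$
Condition (S), with identical realizations, gives
$$|H(t,m,\varphi\pm\Pi_\delta)-H(t,m,\varphi)|\le\sup_\kappa|\mathcal L_0^\kappa\Pi_\delta|.$$
The growth assumption makes $u-\Pi_\delta$ and $-v-\Pi_\delta$ coercive. So Proposition 5 applies to $u-\Pi_\delta$ and $v+\Pi_\delta$, with $\gamma=\delta/T^2$. Let $\delta\to0$. ∎

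## 5. Proof of Theorem 2

**The finite system.** Freezing the terms $u^N(t,\mathbf x^{i,n})$ turns (4) into finitely many scalar Isaacs equations with bounded Lipschitz coefficients. These are well posed for bounded uniformly continuous data [2]. By scalar comparison, the resulting map is a contraction in an exponentially time-weighted supremum norm. Its fixed point is the unique solution, and uniqueness gives symmetry. The iteration preserves the barriers $\pm Ce^{C(T-t)}(1+|\mu|)$, so
$$|u^N(t,\mu)|\le C(1+|\mu|)\quad\text{uniformly in }N.\tag{23}$$
The cutoff $k\le N^2$ plays no further role. What follows also applies to any continuous symmetric solutions of the untruncated system that satisfy (23).

We use half-relaxed limits, as in Barles–Souganidis [21].

**Step 1: consistency.** A *labelled configuration* is a measure $m=N^{-1}\sum_i\delta_{(x_i,z_i)}$. Keep the labels fixed when particles move, and let offspring inherit them. Let $H_N(t,m,\varphi)$ be (3) with one control pair $(a_i,b_i)$ per particle.

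By Taylor's formula, the right side of (4), applied to $\varphi$, equals $H_N(t,m,\varphi)$ up to an error. On compact sets, this error is $O(1/N)$ if $\varphi$ has bounded type, and remains so when $\pm\Pi_\delta$ is added. For a general test function it is
$$O\Big(N^{-2}\sum_i(1+|x_i|^4)\Big).$$
This tends to zero if $m_N\to m$ with convergence of second moments, since then $\max_i|x_i|^2/N\to0$.

Suppose $u^N-\varphi$ is maximal at a configuration, among all labelled configurations in a fixed neighbourhood of it. For large $N$, each jump of $u^N$ is then at most the corresponding jump of $\varphi$. If $t<T$, the viscosity inequality gives
$$-\partial_t\varphi-H_N(t,m,\varphi)\le\text{the error above}.\tag{24}$$

We need an elementary *marking fact*. Suppose measures made of atoms of mass $1/N$ converge weakly to a nonzero measure. Let $\Gamma$ extend the limit by one coordinate in a compact metric space. Then the atoms can be marked so that the marked measures converge to $\Gamma$.

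To see this, couple the normalized measures with the normalized $\Gamma$ so that the common coordinates are close in probability. Mark the atoms independently with the resulting conditional laws. Integrals of bounded continuous functions then have the correct limiting mean and variance $O(1/N)$, so suitable deterministic markings exist.

It follows that
$$H_N(t_N,m_N,\varphi)\to H(t,m,\varphi)\quad\text{when }(t_N,m_N)\to(t,m),\tag{25}$$
provided second moments converge when $\varphi$ is not of bounded type. For the upper bound, approximate a nearly optimal $a$ by marking, and take a weak limit of best responses. For the lower bound, take a weak limit of optimal profiles $\mathbf a$, and approximate a nearly optimal response by marking.

**Step 2: relaxed limits.** Fix $\delta>0$. Let $\overline u_\delta(t,\mu)$ be the supremum of all subsequential limits of $(u^N-\Pi_\delta)(t_N,\mu_N)$ with $(t_N,\mu_N)\to(t,\mu)$. Define $\underline u_\delta$ as the corresponding infimum for $u^N+\Pi_\delta$. By (23) and a diagonal argument, $\overline u_\delta$ and $-\underline u_\delta$ are coercive.

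Let $\overline u_\delta-\varphi$ have a finite local maximum at $(t_0,m_0)$, with $t_0<T$ and $\varphi$ of bounded type. Choose a convergence-determining sequence $(e_i)$, containing $1$, with bounded continuous $x$-derivatives up to order two. Put
$$\zeta(t,m)=|t-t_0|^4+\sum_i2^{-i}\|e_i\|_{C^2}^{-4}\langle m-m_0,e_i\rangle^4.$$
Maximize $u^N-\Pi_\delta-\varphi-\zeta$ over labelled configurations in a small closed weak neighbourhood of $(t_0,m_0)$.

By the marking fact, a sequence attaining $\overline u_\delta(t_0,\bar m_0)$ can be labelled so as to converge to $m_0$. Along the corresponding subsequence, every limit point of the maximizers has $\zeta=0$. So the maximizers converge to $(t_0,m_0)$, and the contribution of $\zeta$ to the particle operator tends to zero, uniformly in the controls.

Now (22), (24) and (25) give
$$-\partial_t\varphi(t_0,m_0)-H(t_0,m_0,\varphi)\le-\delta/T^2.$$
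The supersolution inequality for $\underline u_\delta$ is symmetric.

**Step 3: terminal values.** Fix $\mu_0$ and $\iota>0$. There is a finite bounded smooth family $e$ such that
$$G-\Pi_\delta(T,\cdot)\le g,\qquad g(\mu):=G(\mu_0)+\iota+|\langle\mu-\mu_0,e\rangle|^2.$$
Indeed, the inequality is automatic outside a compact set. On that set, use continuity of $G$, separation of measures by smooth functions, and a finite covering.

If $u^N-\Pi_\delta-g-Q(T-t)$ has a positive maximum, that maximum is attained at some $t<T$, in a compact set independent of $N$ and of $Q\ge0$. For large $N$, (22) and (24) then force $Q\le C$. Choosing $Q$ larger shows that $\overline u_\delta(T,\mu_0)\le G(\mu_0)+\iota$. Letting $\iota\to0$ and arguing symmetrically,
$$\overline u_\delta(T,\cdot)\le G\le\underline u_\delta(T,\cdot).$$

**Step 4: convergence.** Proposition 5 gives $\overline u_\delta\le\underline u_\delta$. Along any convergent sequence, $\Pi_\delta=O(\delta)$. Letting $\delta\to0$, we see that all subsequential limits of $u^N(t_N,\mu_N)$ with $(t_N,\mu_N)\to(t,\mu)$ coincide.

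Call their value $u(t,\mu)$. A diagonal argument shows that $u$ is continuous and that the convergence is uniform on compact sets. Clearly $u(T,\cdot)=G$, and $u$ inherits (23).

**Step 5: the limit is a solution.** Let $u-\varphi$ have a local maximum at $(t_0,m_0)$, with $t_0<T$ and $\varphi$ any test function. Repeat Step 2 with $\delta=0$, adding $\langle m-m_0,|x|^2\rangle^4$ to $\zeta$.

On the chosen neighbourhood, $u^N-\varphi$ is uniformly bounded above by (23). So the maximizers have bounded second moments. Compare them with configurations that converge to $m_0$ together with their second moments. By Step 4, $\zeta\to0$ at the maximizers, so their second moments converge too.

Now (24) and (25) give the subsolution inequality. The supersolution inequality is symmetric. Labelled solutions are plain solutions, so both uniqueness statements follow from Theorem 1. Without branching, the entire proof can be carried out with $k=N$. ∎

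## 6. Proof of Theorem 3

On $\mathcal P$ with $d=1$, take
$$H=\int h(Df)\,dm,\qquad h(p)=\big||p|-\tfrac14\big|=\min_{a=\pm1/4}\ \max_{b=\pm1}\,b(p-a).$$
Let $X,X^*$ be independent with law $\mu$. Define
$$u(t,\mu)=\frac{T-t}{16}-\frac12\mathbb E|X-X^*|,\qquad v(t,\mu)=\min\mathbb E[pX].$$
The minimum is over couplings of $X$ with a variable $p$ uniform on $\{\pm\frac14\}$. Both functions are $d_1$-Lipschitz.

Taking $X^*$ independent of $(X,p)$ gives
$$\mathbb E[pX]=\mathbb E[p(X-X^*)]\ge-\tfrac14\mathbb E|X-X^*|.$$
Hence $u(T,\cdot)\le v(T,\cdot)$. However, $u(t,\delta_0)>0=v(t,\delta_0)$ for $t<T$. It remains to check the two viscosity inequalities.

**$v$ is a plain supersolution.** Let $\varphi$ touch $v$ from below, and take an optimal pair $(X,p)$. Perturbing $X$ in an arbitrary bounded random direction gives $Df(X)=p$. Therefore $H=0$. Also $\partial_t\varphi=0$.

**$u$ is a plain subsolution.** Let a plain $\varphi$ touch $u$ from above. For $\xi\in C_c^\infty$ and small $s$, the map $x\mapsto x+s\xi(x)$ is increasing. Differentiating along these maps gives
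$$Df(X)=P:=-\mathbb E[\operatorname{sgn}(X-X^*)\mid X].$$
The variable $P$ has mean zero and is a nonincreasing function of $X$. Let $w=\mathbb P(P>0)$. By antisymmetry of the sign,
$$\mathbb E[P;\,P>0]=\mathbb E[-P;\,P\le0]=w(1-w).$$
Consequently,
$$H=\mathbb E\,h(P)\ge w\,|\tfrac34-w|+(1-w)\,|w-\tfrac14|.$$
The right side is symmetric under $w\mapsto1-w$. For $w\le\frac12$, it is at least $\frac14(w+|w-\frac14|)\ge\frac1{16}$. Thus $-\partial_t\varphi-H=\frac1{16}-H\le0$. ∎
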